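\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\bA}{\mathbb A}\newcommand{\eps}{\varepsilon}\newcommand{\cO}{\mathcal O}\newcommand{\F}{\mathcal F}
\newcommand{\g}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\p}{\mathfrak p}\newcommand{\m}{\mathfrak m}
\newcommand{\su}{\mathfrak{su}}\newcommand{\so}{\mathfrak{so}}\newcommand{\fsp}{\mathfrak{sp}}\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\pp}{\mathsf p}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\df}{def}

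\begin{document}
\title[The density hypothesis in the eigenvalue aspect]{Sarnak's density hypothesis in the eigenvalue aspect on compact arithmetic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Sarnak's density hypothesis in the Laplace eigenvalue aspect for every anisotropic, simply connected, absolutely almost simple group over a number field whose symmetric space is not a point. It holds at every finite place, for every level and every $K$-type. It follows from an essentially optimal bound for the second moment of Hecke eigenvalues, in which the degree of the Hecke operator is unrestricted. As a consequence, Hecke points equidistribute in mean square down to the pigeonhole scale, and the Diophantine exponent of Ghosh--Gorodnik--Nevo on the symmetric space is optimal.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

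This paper concerns the number of Hecke--Maass forms of large Laplace eigenvalue that violate the Ramanujan bound at a given place. Ramacher and Wakatsuki \cite{RW} showed that on a compact arithmetic quotient the Hecke eigenvalues of the forms of any fixed $K$-type follow the Plancherel law. Spherical results of this kind are due to Sarnak \cite{Sa}, Matz--Templier \cite{MT} and Finis--Matz \cite{FM}, among others. For general groups such formulas control only Hecke operators whose degree is a small power of the eigenvalue. Sarnak's density hypothesis \cite{Sa,SX}, which replaces the Ramanujan bound in applications, requires operators whose degree is as large as the family.

In the eigenvalue aspect the hypothesis was proved by Sarnak \cite{Sa} for $\SL(2,\Z)$, by Blomer--Buttcane--Raulf \cite{BBR} for $\SL(3,\Z)$, and by Assing--Jana \cite{AJ} for $\mathrm{GL}(n,\Z)$. Forms of $\SL(2)$ are studied in \cite{FHMM,FGN,Ke}, and for the level aspect we refer to \cite{SX,GK,ABN}. The higher rank results rest on Whittaker coefficients, which a compact quotient does not have.

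Let $H$ be an anisotropic, simply connected, absolutely almost simple group over a number field $F$. Let $K$ be a maximal compact subgroup of $G=H(F\otimes\R)$, and assume that $d:=\dim G/K>0$. Fix a level, a $K$-type $\sigma$, and a finite set $S$ of finite places. The forms of type $\sigma$ with eigenvalue $\mu_j^2\le\mu^2$ constitute a family of size $O(\mu^d)$. Our main result, Theorem \ref{thm:main}, states that their Hecke eigenvalues satisfy
\begin{equation}\label{eq:intro}
\sum_{\mu_j\le\mu}|\lambda_j(\alpha)|^2\ll_\eps(\mu\deg\alpha)^\eps\,\big(\mu^d\deg\alpha+(\deg\alpha)^2\big)
\end{equation}
for all $\mu\ge1$ and all $\alpha\in H(F_S)$. The first term is the one dictated by the Plancherel law, and for trivial $\sigma$ the second is the contribution of the constant function. Corollary \ref{cor:density} deduces the density hypothesis: at a finite place $v$, at most $O_\eps(\mu^{2d/\pp+\eps})$ members of the family have integrability exponent $\pp(\pi_v)\ge\pp$. Corollaries \ref{cor:points} and \ref{cor:dioph} give the optimal scale for the equidistribution of Hecke points and the optimal Diophantine exponent on $G/K$. Ghosh--Gorodnik--Nevo \cite{GGN} obtained optimal exponents under a temperedness assumption. Jana--Kamber \cite{JK} predicted optimality for general simply connected groups, and the case $\SL(n,\Z[1/p])$ is settled in \cite{AJ}. We do not treat non-compact quotients or density at archimedean places. Our constants depend on $S$ and are ineffective.

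Following Sarnak--Xue \cite{SX}, we bound \eqref{eq:intro} by the trace of a non-negative kernel. We sort conjugacy classes by their points in the Steinberg base, as in \cite{FLN} and, for quaternion algebras, \cite{FHMM}. One ingredient is a bound for $p$-adic orbital integrals without the power of $p$ lost in \cite[Section 7 and Appendix B]{ST}. For regular classes it is related to the theorem of Aizenbud--Avni \cite{AA} on rational singularities. We obtain it from a projection argument of the kind used by Serre \cite{Se}.

The main difficulty is archimedean. The test function lives on a tube of width $1/\mu$ around $K$, and its orbital integrals are large near the singular classes. They have to be summed over a lattice whose mesh varies greatly with the direction, and which may be too coarse to resolve the scale $1/\mu$. This happens already for hyperbolic manifolds. We prove a sharp estimate for these integrals, and show that the fine directions of the lattice are transversal enough to the singular set to compensate for them.

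Section \ref{sec:example} presents the results for division algebras. Orbital integrals are estimated in Section \ref{sec:orb} and summed in Section \ref{sec:count}. The main theorem and its corollaries are proved in Section \ref{sec:main}, and Section \ref{sec:ex} contains further examples. Implied constants may depend on $H$, the level, $S$, $\sigma$ and $\eps$. We write $x_+:=\max(x,0)$, and $\delta>0$ is always sufficiently small.

\section{The density theorem for cocompact lattices in $\SL(n,\R)$}\label{sec:example}

Let $D$ be a central division algebra of degree $n\ge2$ over $\Q$ which splits over $\R$, and let $\Gamma\subset G=\SL(n,\R)$ be the group of norm one units in a maximal order. Here $K=\mathrm{SO}(n)$ and $d=(n-1)(n+2)/2$. Fix a prime $p$ at which $D$ splits, and an orthonormal basis $\{\phi_j\}$ of Hecke--Maass forms in $L^2_\sigma(\Gamma\backslash G)$. Normalize the Satake parameter of $\phi_j$ at $p$ to have determinant one, and let $p^{\theta_j(p)}$ be the largest absolute value of its entries. Thus $\theta_j(p)=0$ for tempered forms, and $\theta_j(p)=(n-1)/2$ for the constant function.

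An unramified representation with parameter $\nu$ has integrability exponent at most $\pp$ if and only if $\operatorname{Re}\nu$ lies in $1-2/\pp$ times the convex hull of the Weyl orbit of $\rho$, see \cite{GK}. Corollary \ref{cor:density} therefore contains the following statement.

\begin{thm}
For $0\le\theta\le(n-1)/2$ and $\mu\ge1$,
\[
\#\{j\mid\mu_j\le\mu,\ \theta_j(p)\ge\theta\}\ll\mu^{d\left(1-\frac{2\theta}{n-1}\right)+\eps}.
\]
\end{thm}

The exponent interpolates linearly between Weyl's law and the single constant function.

\section{Bounds for orbital integrals}\label{sec:orb}

Let $r$ be the absolute rank of $H$, and $\Phi$ the root system of a maximal torus $T$ over $\overline F$. For $t\in T$ put $\Phi_t:=\{\beta\in\Phi\mid\beta(t)=1\}$ and $N_t:=|\Phi_t|/2$. By Steinberg's theorem, centralizers of semisimple elements of $H$ are connected. A \emph{class} will always mean a semisimple geometric conjugacy class.

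\subsection{Volumes of classes}
Fix a place $v$. If $v$ is complex, we regard $H(F_v)$ as a real group by restriction of scalars, which changes the measures below by bounded factors. Let $L$ be a Levi subgroup of $H$ over $F_v$ or, if $v$ is archimedean, the centralizer of an element of a fixed compact torus.

Let $C$ be a class of $L$ defined over $F_v$. Its tangent space at $\gamma$ is identified with $\mathfrak l/\mathfrak l_\gamma\simeq\mathfrak l_\gamma^\perp$, so the Killing form of $H$ defines an invariant density on $C(F_v)$. Multiplying it by $|D(\gamma)|_v^{1/2}$, where $D(\gamma):=\det(1-\Ad\gamma\mid\mathfrak l/\mathfrak l_\gamma)$, we obtain a measure $m_C$. A point has mass one. We write $J_v(C,f):=\int f\,dm_C$, and $J^L(\gamma,f)$ for the integral over the $L(F_v)$-orbit of $\gamma$.

\begin{lem}\label{lem:vol}
The following bounds are uniform in $C$.
\begin{enumerate}
\item If $v$ is finite and $\Omega\subset L(F_v)$ is compact, then $m_C(\Omega)\ll_\Omega1$.
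\item For $L=H$ there is a constant $c_0$ such that $m_C(H(\cO_v))\le c_0$ for all $v$ outside a finite set.
\item If $v$ is archimedean and $z\in L$ is central, then $m_C(z\exp\{Y\in\mathfrak l\mid|Y|\le\delta\})\ll\delta^{\dim C/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (2), read ``integral'' for ``bounded'' when it refers to points or coefficients. In case (3), translate to $z=1$. We may assume that $C$ meets the set in question. Over an extension $E/F_v$ whose degree is $O(1)$, the group $L$ splits and $C$ contains a bounded element $t$ of a split maximal torus.

Let $L_1$ be the Levi subgroup of $L_E$ whose roots are those in the rational span of the roots of $L_t$, and let $L_1U$ and $L_1U^-$ be opposite parabolic subgroups. The image of $t$ in the adjoint group of $L_1$ lies in a finite set. After enlarging $E$ we may thus write $t=z_1s$, with $z_1$ central in $L_1$ and $s$ in a fixed finite set of torsion points. Let $C_s$ be the class of $s$ in $L_1$. Since $L_t\subset L_1$, the class $C$ fibres over $L/L_1U$ with fibre $z_1C_sU$. For $w$ in the Weyl group we get open immersions
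\[
\psi_w:U^-\times C_s\times U\to C,\qquad(u^-,l,u)\mapsto(wu^-)\,z_1lu\,(wu^-)^{-1}.
\]
Every $E$-point of the flag variety is represented by some $wu^-$ with $u^-$ bounded. Hence every bounded point of $C(E)$ is the image of a bounded point under some $\psi_w$.

The map $u\mapsto t^{-1}utu^{-1}$ of $U$ has Jacobian $\det(\Ad t^{-1}-1\mid\mathfrak u)$. This cancels the contribution of $\mathfrak u\oplus\mathfrak u^-$ to $D(t)^{1/2}$, up to a square root of $\pm\det(\Ad t\mid\mathfrak u)$. In the chart $\psi_w$, the density $m_C$ is therefore the absolute value of a bounded multiple of $du^-\wedge\omega_s\wedge du$, where $\omega_s$ is a fixed invariant volume form on $C_s$. There are finitely many $C_s$, and they are smooth affine varieties defined over number fields. So this form is a sum of wedge products of coordinate differentials with fixed polynomial coefficients.

Expand all coordinates in an $F_v$-basis of $E$, taken to be an integral basis if $v$ is finite. Then $\psi_w^{-1}(C(F_v))$ is a subvariety $Z\subset F_v^m$ of dimension $\dim C$, where $m$ and the degrees of the defining equations are $O(1)$. On the bounded part of $Z$ we have $m_C\ll\sum_{|I|=\dim C}|dx_I|$. By B\'ezout's theorem, a fibre of the projection $x_I$ contains $O(1)$ points of $Z$ at which $dx_I\ne0$. The integral of $|dx_I|$ is thus at most a constant times the volume of a bounded box. This proves (1) and (2).

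In case (3) we may take $t$ close to $1$. Then $L_t=L_1$, the class $C_s$ is a point, and $u=1+O(\delta)$. Rescaling the coordinates of $u$ by $\delta^{-1}$ produces the factor $\delta^{\dim U}=\delta^{\dim C/2}$.
\end{proof}

\subsection{Hecke operators}
Let $v$ be finite, and let $K_v\subset H(F_v)$ be an open compact subgroup of volume one. For $\alpha\in H(F_v)$ let $h$ be the characteristic function of $K_v\alpha K_v$, and put $\deg\alpha:=|K_v\alpha K_v/K_v|$ and $h^*(g):=h(g^{-1})$.

\begin{lem}\label{lem:hecke}
One has $J_v(C,h*h^*)\ll(\deg\alpha)^{1+\eps}$ uniformly in $C$ and $\alpha$.
\end{lem}

\begin{proof}
Let $\Xi$ be Harish-Chandra's function and $\varsigma(g):=1+\log\|g\|$. The function $h*h^*$ is a matrix coefficient of a $K_v$-fixed vector in the regular representation, so $h*h^*\ll\deg\alpha\cdot\Xi$. On its support $\varsigma\ll\log(2\deg\alpha)$. It therefore suffices to show, for some large $B$, that the orbital integrals of compactly supported $K_v$-bi-invariant functions with $|f|\le\Xi\varsigma^{-B}$ are uniformly bounded.

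The set $C(F_v)$ consists of $O(1)$ orbits. Given $\gamma\in C(F_v)$, let $P=LU$ be the parabolic subgroup for which the eigenvalues of $\Ad\gamma$ have absolute value $1$ on $\mathfrak l$ and less than $1$ on $\mathfrak u$. Up to conjugacy there are finitely many such $P$. By parabolic descent, $J^H(\gamma,f)$ is a constant times $J^L(\gamma,f_P)$. The constant term $f_P$ is bi-invariant under a fixed open compact group $K_L$, and $f_P\ll\Xi_L\varsigma^{-B'}$, where $B'$ is as large as we please if $B$ is large \cite[Proposition II.4.5]{Wa}. After conjugation, $\gamma=z\gamma'$ with $z$ central in $L$ and $\gamma'$ in a fixed open compact set $\omega$.

By Howe's conjecture, proved by Clozel \cite{Cl1}, the regular orbital integrals at points of $\omega$ span a finite-dimensional space of functionals on $C_c(K_L\backslash L(F_v)/K_L)$. Choose a basis $J^L(\gamma_i,\cdot)$ and dual functions $f_i$. By the linear independence of Shalika germs \cite{HC}, a function whose regular orbital integrals vanish near $\gamma'$ has vanishing orbital integral at $\gamma'$. Hence
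\[
J^L(\gamma,f_P)=\sum_iJ^L(\gamma',f_i)\,J^L\big(\gamma_i,f_P(z\,\cdot)\big).
\]
The first factors are bounded by Lemma \ref{lem:vol}(1). For $l$ in the orbit of $\gamma_i$ we have $\Xi_L(zl)=\Xi_L(l)$ and $\varsigma(zl)\gg\varsigma(l)$. The second factors are thus bounded, because regular orbital integrals of $\Xi_L\varsigma^{-B'}$ converge for large $B'$ by a theorem of Harish-Chandra, see \cite{Cl2}.
\end{proof}

\subsection{Tubes around the maximal compact subgroup}\label{sec:tube}
Now let $v$ be archimedean and $e=e_v:=[F_v:\R]$. Let $\g=\fk\oplus\p$ be a Cartan decomposition of the real Lie algebra of $H(F_v)$, and $K_v$ the corresponding maximal compact subgroup, which is connected. Put $d_v:=\dim\p$ and
\[
K_{v,\delta}:=K_v\exp\{X\in\p\mid|X|\le\delta\},\qquad j_v(C):=\delta^{-d_v}m_C(K_{v,\delta}).
\]
The root system of $\g_\C$ consists of $e$ copies of $\Phi$. Let $T_K$ be a maximal torus of $K_v$. Its centralizer in the complexified group is a maximal torus, which we identify with $T^e$. Put $r_0:=er-\dim T_K$. The restrictions of the roots to $T_K$ form a multiset $\Psi=\Psi_\fk\sqcup\Psi_\p$, consisting of the non-trivial weights of $T_K$ on $\fk_\C$ and on $\p_\C$. Thus $d_v=r_0+|\Psi_\p|$. For $k\in T_K$ set $[\beta]_k:=\delta+|\beta(k)-1|$. For every $\Psi'\subset\Psi$ one has
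\begin{equation}\label{eq:move}
\dist\Big(k,\bigcap_{\beta\in\Psi'}\ker\beta\Big)\ll\max_{\beta\in\Psi'}|\beta(k)-1|.
\end{equation}

\begin{proposition}\label{prop:tube}
Let $C$ be the class of $t\in T$, and suppose that $j_v(C)\ne0$. Then there is a $k\in T_K$ at distance $O(\delta)$ from $C\cap T^e$ such that
\[
j_v(C)\ll\delta^{-r_0-eN_t}\prod_{\beta\in\Psi_\fk}[\beta]_k^{1/2}\prod_{\beta\in\Psi_\p}[\beta]_k^{-1/2}.
\]
\end{proposition}

\begin{proof}
We first show that if $C$ meets a ball $B$ of radius $O(\delta)$ around $k\in T_K$, then $\dist(k,C\cap T^e)\ll\delta$ and
\begin{equation}\label{eq:ball}
m_C(B)\ll\delta^{|\Psi|-eN_t}\prod_{\beta\in\Psi}[\beta]_k^{-1/2}.
\end{equation}
Fix a large constant $A$. Apply \eqref{eq:move} at most $|\Psi|$ times, each time moving $k$ by $O_A(\delta)$ and enlarging $\delta$ by a bounded factor. In this way we may assume that $B\subset k\exp\{|Z|\le\delta\}$, and that every $\beta$ satisfies $\beta(k)=1$ or $|\beta(k)-1|\ge A\delta$.

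Let $\m:=\g_k$. For $V\in\m^\perp$ put $X:=(\Ad k^{-1}-1)^{-1}V$, so that $|X|\le|V|/A\delta$. For $Y\in\m$,
\[
e^Xke^Ye^{-X}=ke^Z,\qquad Z=\log(e^{X+V}e^Ye^{-X}).
\]
As a function of three independent variables, $Z$ vanishes for $V=Y=0$, so its derivative in $X$ is $O(|V|+|Y|)$. On $|V|,|Y|\le2\delta$, the derivative of $V+Y\mapsto Z$ is therefore $1+O(1/A)$, and the image contains the ball $|Z|\le\delta$. So every point of $C\cap B$ has the form $e^Xye^{-X}$ with $y=ke^Y$. In particular $C\cap T^e$ has a point within $O(\delta)$ of $k$.

The variable $X$ ranges over a set of volume $\asymp\delta^{\dim\m^\perp}/|D(k)|$. The element $y$ lies in one of $O(1)$ classes $C'$ of the centralizer of $k$, and $|\det(1-\Ad y\mid\m^\perp)|\asymp|D(k)|$. Hence $m_C$ pulls back to a measure comparable to $|D(k)|^{1/2}\,dX\,dm_{C'}$. Lemma \ref{lem:vol}(3) gives
\[
m_C(B)\ll\delta^{\dim\m^\perp}|D(k)|^{-1/2}\delta^{N(\m)-eN_t},
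\]
where $N(\m)$ is the number of positive roots of $\m_\C$. This is \eqref{eq:ball}.

Every point of $C\cap K_{v,\delta}$ lies within $O(\delta)$ of a $K_v$-conjugate of some $k\in T_K$. As $C\cap T^e$ is a Weyl orbit, these $k$ lie in $O(1)$ balls of radius $O(\delta)$. By Weyl's integration formula, the $\delta$-neighbourhood in $K_v$ of the conjugates of such a ball has volume $\ll\delta^{\dim T_K}\prod_{\Psi_\fk}[\beta]_k$. It is therefore covered by $O(\delta^{-|\Psi_\fk|}\prod_{\Psi_\fk}[\beta]_k)$ balls of radius $O(\delta)$. Multiplying by \eqref{eq:ball} and by $\delta^{-d_v}$ yields the assertion.
\end{proof}

Let $\m$ be the centralizer in $\g$ of an element of $T_K$, with derived algebra $\m'$. Define
\[
s(\m):=\dim(\m\cap\p)-N(\m),\qquad\df(\m):=N(\m)+\rk\m'_\C-\dim(\m'\cap\p).
\]
By the Iwasawa decomposition, $s(\m)$ is at most the real rank of $\g$, and
\begin{equation}\label{eq:def}
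\df(\m)=\rk\m'_\C-\rk_\R\m'+N(\text{anisotropic kernel of }\m)\ge0.
\end{equation}
We call $\m$ \emph{adapted} to $t$ if its roots contain a Weyl conjugate of $\Phi_t$ in each copy of $\Phi$. For $l\ge r_0$ put
\[
W_l(k):=\delta^{-r_0}\max_{\mathcal B}\prod_{\beta\in\mathcal B}[\beta]_k^{-1},
\]
where $\mathcal B$ runs over the linearly independent subsets of $\Psi$ with at most $l-r_0$ elements. Summing over a maximal $\delta$-separated subset of $T_K$, which we call a $\delta$-net, we have
\begin{equation}\label{eq:net}
\sum_kW_{er}(k)\ll\delta^{-er-\eps}.
\end{equation}

\begin{cor}\label{cor:tube}
Let $k$ be as in Proposition \ref{prop:tube}. With maxima taken over the $\m$ adapted to $t$,
\[
j_v(C)\ll\delta^{-\max(eN_t+s(\m))}\qquad\text{and}\qquad j_v(C)\ll\delta^{-\max(eN_t-\df(\m))}\,W_{er}(k).
\]
If $t$ is regular and $a$ is the real rank of $\g$, then also $j_v(C)\ll W_a(k)$.
\end{cor}

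\begin{proof}
For $0\le\tau\le\log(1/\delta)$ let $\Psi_\tau:=\{\beta\in\Psi\mid|\beta(k)-1|\le\exp(-\tau)\}$. Discard the values of $\tau$ within a large constant of $\log(1/\delta)$ or of one of the numbers $-\log|\beta(k)-1|$. For the remaining $\tau$, \eqref{eq:move} shows that $\Psi_\tau$ is the set of non-trivial weights of some $\m_\tau$ adapted to $t$. Counting dimensions gives
\[
r_0+\tfrac12|\Psi_\tau\cap\Psi_\p|-\tfrac12|\Psi_\tau\cap\Psi_\fk|=s(\m_\tau)=r_0+\rk\Psi_\tau-\df(\m_\tau).
\]
Since $-\log[\beta]_k$ is the measure of $\{\tau\mid\beta\in\Psi_\tau\}$ up to $O(1)$, Proposition \ref{prop:tube} says that
\[
\log j_v(C)\le\int\big(eN_t+s(\m_\tau)\big)\,d\tau+O(1).
\]
Choosing $\mathcal B$ greedily, we also have $\log W_l(k)=\int\min(l,r_0+\rk\Psi_\tau)\,d\tau+O(1)$. The three bounds follow.
\end{proof}

\section{Counting in the Steinberg base}\label{sec:count}

\subsection{The lattice}
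Let $\chi_1,\dots,\chi_r$ be the characters of the fundamental representations, with highest weights $\omega_i$. A class $C$ is determined by $c=\chi(C)\in\overline F^r$. The Galois group of $F$ permutes the indices. If $C$ is defined over $F$, it permutes the $c_i$ accordingly, so $c_i$ lies in the field $F_i$ cut out by the stabilizer of $i$.

Let $\Lambda$ be a dominant real coweight, invariant under the Galois group and under $-w_0$. Put
\[
x_i:=\langle\omega_i,\Lambda\rangle,\qquad x(J):=\sum_{i\in J}x_i,\qquad|x|:=\sum_{i=1}^rx_i=\langle\rho,\Lambda\rangle.
\]
The aim of this section is the following estimate.

\begin{proposition}\label{prop:count}
Suppose that $|x|\ge d\log(1/\delta)$. For one $i$ in each Galois orbit, let $\mathfrak a_i$ be a fractional ideal of $F_i$ of norm $\gg\exp(-[F_i:F]x_i)$. Then
\[
\sum_C\ \prod_{v\mid\infty}j_v(C)\ll\delta^{-\eps}\exp|x|,
\]
where $C$ runs over the classes defined over $F$ with $c_i\in\mathfrak a_i$.
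\end{proposition}

We share $x_i$ among the archimedean places by setting
\begin{equation}\label{eq:share}
y_i=y_{i,v}:=\frac{d_v}{e_v}\frac{x_i}{|x|},\qquad\text{so that}\qquad x_i\ge\log(1/\delta)\sum_ve_vy_{i,v}.
\end{equation}
Call $i$ \emph{coarse} at $v$ if $y_{i,v}<1$, and let $I_v$ be the set of coarse indices. The classical types are $A_r$ $(r\ge1)$, $B_r$ $(r\ge2)$, $C_r$ $(r\ge3)$ and $D_r$ $(r\ge4)$, and $n$ denotes the dimension of the standard representation. In type $D_4$, that representation is chosen separately at each place, so that a real form is some $\so(a,b)$. Signatures of non-compact forms are written with $1\le a\le b$.

For exceptional types, let $\varrho_\ell$ be the minimum over $\Lambda$ of the sum of the $\ell$ smallest $x_i/|x|$. By concavity it is attained on an extreme ray of the cone of self-dual dominant coweights, so it can be read off from the inverse Cartan matrix. In the last column below, the value after the semicolon belongs to the complex group.
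\begin{equation}\label{eq:table}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l}
&\varrho_1,\dots,\varrho_{r-1}&d_v/e_v\text{ for non-compact }\g\\\hline
G_2&\frac13&8;\ 7\\
F_4&\frac18,\frac13,\frac35&28,16;\ 26\\
E_6&\frac1{11},\frac2{11},\frac13,\frac{11}{21},\frac57&42,40,32,26;\ 39\\
E_7&\frac1{17},\frac17,\frac{13}{49},\frac{13}{33},\frac{14}{25},\frac34&70,64,54;\ \frac{133}2\\
E_8&\frac1{23},\frac2{17},\frac7{34},\frac7{22},\frac{41}{91},\frac35,\frac79&128,112;\ 124
\end{array}
\end{equation}

\subsection{Regular classes}

\begin{lem}\label{lem:coarse}
Let $\g$ be non-compact and $I_v\ne\emptyset$. Then $\g$ is $\su(a,b)$, $\so(a,b)$ or $\fsp(a,b)$ with $a<b$, and there is an $i_0\ge1$ with the following properties. In type $A$ one has $I_v=\{i\mid\min(i,n-i)\le i_0\}$ and $2a+2i_0<n$. In the other types $I_v=\{1,\dots,i_0\}$, with $2a+i_0\le r$ in type $C$ and $2a+i_0+2\le r$ in types $B$ and $D$.
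\end{lem}

\begin{proof}
The exceptional types are excluded by \eqref{eq:table}. In type $A$ the extreme self-dual rays are $x_i=\min(i,n-i,m)$, with $|x|=m(n-m)$. In the other types they are $\Lambda=(1,\dots,1,0,\dots,0)$ and, in type $D$, $(1,\dots,1,-1)$. On these rays, and hence always,
\[
x_i/|x|\ge\min\big(i/Q,\,1/(n-1)\big),\qquad Q=\tfrac{n^2}4,\ \tfrac{r^2}2,\ \tfrac{r(r+1)}2,\ \tfrac{r(r-1)}2\quad\text{in types }A,B,C,D.
\]
Here $i\le n/2$ in type $A$. At spin nodes one has $x_i/|x|\ge1/(n-1)$. Every non-compact form has $d_v/e\ge n-1$, and those not listed in the lemma have $d_v/e\ge Q$. By the monotonicity of the $x_i$, the set $I_v$ has the stated shape, with $i_0d_v<Q$.

Put $w:=ai_0$. In type $A$, $d_v=2ab$ and $b\ge n/2$ give $4w<n$. In type $C$, $d_v=4ab$ and $b\ge r/2$ give $4w\le r$. Both claims follow from $2a+2i_0\le4w$. In types $B$ and $D$, the inequality $n-1\le ab<Q$ forces $r\ge5$ and $b>1.7r$. Hence $3.4w<r$, and $2a+i_0+2\le2w+3\le r$.
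\end{proof}

\begin{lem}\label{lem:regular}
Fix an archimedean place $v$ and the values of the $c_i$ for $i\in I_v$. There are balls $B\subset\C^r$ of radius $O(\delta)$ and weights $w_B>0$, with
\[
\sum_Bw_B\ll\delta^{-e(r-|I_v|)-\eps},
\]
such that every regular class with these values and $j_v(C)\ne0$ satisfies $c\in B$ and $j_v(C)\ll w_B$ for some $B$.
\end{lem}

\begin{proof}
If $\g$ is compact, all indices are coarse and $j_v(C)\ll1$. If $I_v=\emptyset$, take balls around $\chi(k)$ for $k$ in a $\delta$-net, and use Corollary \ref{cor:tube} and \eqref{eq:net}.

In the remaining cases Lemma \ref{lem:coarse} applies and $j_v(C)\ll W_a(k)$. Parametrize the compact part of $T$ by the usual angles $\theta_i$. It equals $T_K$, except for $\so(a,b)$ with $ab$ odd, where $r_0=1$ and $T_K=\{\theta_1=0\}$. A root involves at most two angles. So each term of the maximum defining $W_a$ depends only on a set of $2a$ angles, which we take to contain $\theta_1$ if $r_0=1$. Its sum over a $\delta$-net in these angles is $O(\delta^{-2a-\eps})$.

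Fix these angles at a point of the net. Let $c'$ be the vector of fundamental characters of the group of the same type in the remaining angles; in type $A$, take their elementary symmetric functions in the eigenvalues. Then $c'$ lies in a bounded part of a real affine space of dimension $r-2a$, and $\chi(k)$ is a Lipschitz function of $c'$. The characteristic polynomial factorizes, so for $i\le i_0$ the difference $\chi_i(k)-c_i'$ is an affine function of $c'_1,\dots,c'_{i-1}$ with bounded coefficients. Since $c=\chi(k)+O(\delta)$, the given values determine $c_1',\dots,c'_{i_0}$ up to $O(\delta)$. By the inequalities of Lemma \ref{lem:coarse}, none of these is a spin character, and they amount to $|I_v|$ independent real coordinates. So $O(\delta^{-(r-2a-|I_v|)})$ balls suffice for each point of the net.
\end{proof}

\subsection{Singular classes}
Fix a partition of $T$ into finitely many smooth irreducible locally closed subvarieties, called \emph{strata}, on each of which $\Phi_t$ is constant and $\chi$ is an immersion. It exists by Noetherian induction, because $\chi$ is finite. In the classical types we also require that the pattern of equalities among the eigenvalues in the standard representation be constant on strata. Outside type $A$ this includes equalities with $\pm1$, and in type $D_4$ it applies to all three standard representations. Finitely many points, specified in the next proof, are made strata of their own.

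Let $\Sigma$ be the stratum of $t$. Call $J\subset\{1,\dots,r\}$ \emph{admissible} if the $d\chi_i$ with $i\notin J$ span $T_t^*\Sigma$. Every admissible set is contained in an admissible set of cardinality $r-\dim\Sigma$. Among the latter choose one, $J(t)$, with maximal $x(J)$.

Let $t$ be singular and $\dim\Sigma\ge1$, so that $\ell:=\rk\Phi_t$ satisfies $1\le\ell\le r-1$. In types $A$ and $C$ put $\kappa:=\ell$ and $\kappa_*:=r$. In types $B$ and $D$ let $\nu$ be the number of distinct eigenvalues of $t$, and put
\[
\kappa_*:=n-1,\qquad\kappa:=\begin{cases}n-\nu&\text{if $1$ or $-1$ is an eigenvalue},\\(3\ell+1)/2&\text{otherwise}.\end{cases}
\]
In these two types $2\le\kappa\le n-3$.

\begin{lem}\label{lem:transversal}
In the classical types there is an admissible $J$ with $x(J)\ge|x|\kappa/\kappa_*$. It satisfies $|J|=\ell$ in type $A$, and $|J|\le2(\kappa+1)/3$ in type $D$.
\end{lem}

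\begin{proof}
In type $A$ the sequence $x_i$ is concave, so its $\ell$ largest terms occupy an interval $J$. The derivative of the characteristic polynomial $P$ along $\Sigma$ is divisible by $\gcd(P,P')$, which has degree $\ell$ and does not vanish at $0$. If this derivative is supported on $\ell$ consecutive monomials, it is zero. So $J$ is admissible.

In the other types, write $\Lambda=(\Lambda_1,\dots,\Lambda_r)$ and $\xi_i:=\Lambda_1+\dots+\Lambda_i$. Then $x_i=\xi_i$ except at the spin nodes. In type $B$ one has $x_r=\xi_*/2$ with $\xi_*:=\xi_r$. In type $D$ one has $x_++x_-=\xi_*$ with $\xi_*:=\xi_{r-1}$. In the range used, the sequence $\xi_i$ is non-decreasing and concave, whence $\xi_*\le2|x|/r$.

Let $\zeta_1^{\pm1},\dots,\zeta_j^{\pm1}$ be the distinct eigenvalues of $t$ other than $\pm1$, with multiplicities $m_l$. The numbers $z_l:=\zeta_l+\zeta_l^{-1}$ are distinct and different from $\pm2$. They are local coordinates on the variety of elements with the same pattern as $t$, which contains $\Sigma$. Away from the spin nodes, $d\chi_1,\dots,d\chi_i$ have the same span as the forms $\sum_lm_lz_l^h\,dz_l$ with $0\le h<i$.

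If $-1$ is not an eigenvalue, the square of the spin character ($\chi_r$, respectively $\chi_++\chi_-$) is a non-zero constant times $\prod(z_l+2)^{m_l}$. Its differential is a non-zero multiple of $\sum m_l\,dz_l/(z_l+2)$. If $-1$ is an eigenvalue, this character vanishes. In type $D$ the same holds for $\chi_+-\chi_-$, the eigenvalue $1$, and $z_l-2$. Since Cauchy--Vandermonde determinants do not vanish, each of the following sets $I$ has admissible complement $J$, of cardinality $r-j$. We must check that $x(I)\le(1-\kappa/\kappa_*)|x|$.

\emph{Type $C$; type $B$ with eigenvalue $-1$; type $D$ with both eigenvalues $\pm1$.} Take $I=\{1,\dots,j\}$. By monotonicity, $x(I)/|x|$ is at most $j/r$, $j/(r-\frac12)$ and $j/(r-1)$, respectively. The first equals $1-\ell/r$, and the other two are at most $(2j+1)/(n-1)=1-\kappa/\kappa_*$.

\emph{Types $B$ and $D$ with exactly one of the eigenvalues $\pm1$.} Take for $I$ the indices $1,\dots,j-1$ and a spin node of least weight. It suffices to show that
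\[
\xi_1+\dots+\xi_{j-1}+\xi_*/2\le2j|x|/(n-1).
\]
The left side is convex in $j$, and the inequality holds for $j=1$. In type $B$ it is an equality for $j=r$. In type $D$ it holds for $j=r-1$, since $\xi_*\ge|x|/(r-1)$.

\emph{Type $D$ with neither eigenvalue.} Here $j=r-\ell$. For $j\ge2$ take $I=\{1,\dots,j-2,+,-\}$. For $j=1$ take the spin node of least weight. Both half-spin characters are non-constant on the curves in question, and the finitely many zeros of their differentials are the points that we made strata of their own. Convexity between $j=2$ and $j=r$, together with $\xi_*\le2|x|/r$, gives $x(I)\le j|x|/r$. So $x(J)\ge\ell|x|/r$, which suffices for $\ell\ge2$ because $r\ge4$. For $\ell=1$ we have $J=\{r-2\}$ and
\[
|x|\le(r-2)\xi_{r-2}+\tfrac{r-1}{r-2}\,\xi_{r-2}\le(r-\tfrac12)\xi_{r-2},
\]
as required.

In the three cases of type $D$, the cardinality $|J|$ equals $\kappa/2+1$, $(\kappa+1)/2$ and $(2\kappa-1)/3$.
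\end{proof}

The next lemma compares the scarcity of a singular class with the size of its orbital integral.

\begin{lem}\label{lem:dichotomy}
Let $t$ be singular, $J=J(t)$, and $v$ archimedean. Then at least one of the following holds.
\begin{enumerate}
\item[(A)] $eN_t+s(\m)\le e\,y(J)$ for all $\m$ adapted to $t$.
\item[(B)] $I_v=\emptyset$, and $eN_t-\df(\m)\le e\,(y(J)-|J|)$ for all $\m$ adapted to $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $eN_t\le N(\m)$, we have $eN_t+s(\m)\le d_v$. This gives (A) if $\g$ is compact or $\dim\Sigma=0$, and we exclude these cases. By the definition of $J(t)$, it suffices to verify (A) or (B) for some admissible set. In the classical types we use the set of Lemma \ref{lem:transversal}, for which $y(J)\ge(d_v/e)\kappa/\kappa_*$. Wherever (B) is claimed, $I_v=\emptyset$ by Lemma \ref{lem:coarse}.

\smallskip
\emph{Step 1: classical forms satisfying} (A). Define the convex functions
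\[
g_m(\kappa):=\sum_{i=1}^m(\kappa+1-i)_+,\quad f_m(\kappa):=\sum_{i=1}^m(\kappa+1-2i)_+,\quad h_m(\kappa):=\sum_{i=1}^m(2\kappa+\tfrac12-2i)_+.
\]
They vanish at $0$, so they are superadditive. We claim that $N_t+s(\m)/e\le\varphi(\kappa)$, with $\varphi$ as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l|l}
\g&d_v/e&\varphi&\text{endpoints}\\\hline
\su(a,b),\ a<b&2ab&a+g_{2a}&1,\ r\\
\fsp(a,b)&4ab&a+\max(g_{2a},h_{2a})&1,\ r\\
\fsp_{2r}(\R)&r(r+1)&r+\kappa^2&1,\ r\\
\fsp_{2r}(\C)&r(r+\frac12)&r/2+\kappa^2&1,\ r\\
\so(a,b),\ a<b&ab&a+f_a&2,\ n-1\\
\so_n(\C)&n(n-1)/4&r/2+f_r&2,\ n-1\\
\so^*(2r)&r(r-1)&r/2+f_r&2,\ n-3
\end{array}
\]
Granting this, it remains to check $\varphi(\kappa)\le(d_v/e)\kappa/\kappa_*$ at the two endpoints, by convexity. At the upper endpoint there is equality in the first six rows. In the last row the inequality reads $r/2\le(r-1)(2r-2)/(2r-1)$. At the lower endpoint the non-constant part of $\varphi$ equals $1$. For $\su(a,b)$ and $\so(a,b)$ the inequality then reads $a+1\le2ab/(a+b-1)$, that is, $(a-1)(b-a-1)\ge0$. The other rows follow by substitution, using $r\ge4$ in the last.

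To prove the claim, first let $\g$ be $\su(a,b)$, $\so(a,b)$ or $\fsp(a,b)$. Conjugate $t$ so that $\Phi_t$ consists of roots of $\m$. The algebra $\m$ is built from blocks $\mathfrak u(a',b')$, $\so(a',b')$ and $\fsp(a',b')$, which partition the standard coordinates of $T$. With $m=\min(a',b')$, \emph{mark} $2m$, $m$ and $2m$ coordinates in such a block, respectively. There are at most $a$ marks for $\so(a,b)$, and at most $2a$ otherwise. Call a root marked if it involves a marked coordinate. Counting dimensions, the contribution of a block to $s(\m)$ is $m$, $m$ and $0$, respectively, minus its number of unmarked positive roots. Therefore
\[
N_t+s(\m)\le a+\#\{\text{marked positive roots of }\Phi_t\}.
\]
For $\fsp(a,b)$ we may subtract $\frac12$ for each mark in a symplectic block.

Now suppose that there are at most $m$ marks. A factor $\mathfrak{gl}_q$ of the centralizer of $t$ has at most $g_m(q-1)$ marked positive roots, and a factor $\so_q$ has at most $f_m(q-1)$. A factor $\fsp_{2q}$ lies in a symplectic block, so it contributes at most $h_m(q)$ after the subtraction. Superadditivity proves the claim for $\su(a,b)$ and $\fsp(a,b)$. In the orthogonal types it bounds the number of marked positive roots by $f_m(\kappa)$, because
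\[
g_m(q-1)\le f_m(2q-2)\qquad\text{and}\qquad g_m(\ell)\le f_m\big((3\ell+1)/2\big).
\]
The first inequality holds term by term. For the second, put $u=\min(m,\ell)$ and note that $u(2\ell+1-u)/2\le u\big((3\ell+1)/2-u\big)$. This proves the claim for $\so(a,b)$.

Marking all coordinates gives $N_t\le f_r(\kappa)$ in the orthogonal types, and $N_t\le\ell^2$ in type $C$. The remaining rows follow, since $s(\m)$ is at most the real rank.

\smallskip
\emph{Step 2: the other classical forms satisfy} (B). For $\so(r,r)$ it suffices that
\[
f_r(\kappa)+2(\kappa+1)/3\le\kappa r^2/(2r-1).
\]
At $\kappa=2$ and $\kappa=2r-3$ the left side equals $3$ and $(r-1)(r-\frac23)$. The inequality holds at both points for $r\ge4$, and hence in between.

In type $A$ let $m\le n-1$ be the largest multiplicity of an eigenvalue of $t$, so that $N_t\le\ell m/2$. For $\fsl_n(\R)$, $\fsl_n(\C)$ and $\su(a,a)$ one has $d_v/er\ge(n+1)/2$. Thus $y(J)\ge\ell(n+1)/2\ge N_t+\ell$.

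For $\fsl_{n/2}(\mathbb H)$ one has $d_v/r\ge(n-1)/2$. The simple ideals of $\m$ are of the form $\fsl_q(\C)$ and $\fsl_q(\mathbb H)$, which contribute $q-1$ and $2q$ to $\df(\m)$. Hence $\df(\m)\ge\ell/2$, which suffices if $m\le n-2$. If $m=n-1$, then $\m=\g$ and $\df(\m)=n\ge\ell$, which suffices as well.

\smallskip
\emph{Step 3: the exceptional forms satisfy} (B). Since $|J(t)|\ge\ell$ and all $y_i\ge1$, it is enough to show that
\[
N_t+\ell-\df(\m)/e\le\varrho_\ell\,d_v/e.
\]
For $\ell=1,2,\dots$, the quantity $N_t+\ell$ is at most $2,5,9,16,25,42,70$ in type $E$, at most $2,6,12$ in type $F_4$, and $2$ in type $G_2$. By \eqref{eq:table} this settles the matter without the term $\df(\m)$, except for four forms.

For $E_{7(-25)}$ only $\ell=6$ remains, and for $E_{6(-14)}$ only $\ell=5$. The real ranks are $3$ and $2$, so $\df(\m)\ge3$ by \eqref{eq:def}, and indeed $39\le\frac34\cdot54$ and $22\le\frac57\cdot32$.

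For $F_{4(-20)}$, of real rank one, \eqref{eq:def} gives $\df(\m)\ge1$ if $\ell=2$. It gives $\df(\m)\ge3$ if $\ell=3$, since $\m'$ is then not quasi-split. We have $5\le\frac13\cdot16$ and $9\le\frac35\cdot16$.

For $E_{6(-26)}$ the right sides exceed $2,4,8,13,18$. This algebra has no non-compact imaginary roots, and so neither has $\m$. The simple ideals of $\m$ are thus compact, complex, $\fsl_q(\mathbb H)$, $\so(2q+1,1)$, or $\g$ itself. None is split, so $\df(\m)\ge\max(1,\ell-2)$. If $\Phi_t$ does not contain $D_4$, then $N_t+\ell\le2,5,9,14,20$, and we are done. Otherwise $\m$ has an ideal of type $D_4$, $D_5$ or $E_6$ from this list, and $\df(\m)\ge9$, which suffices.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}
Enlarge $\mathfrak a_i$ so that its norm is $\asymp\exp(-[F_i:F]x_i)$, and put $X_i:=\exp(x_i/[F:\Q])$. By Minkowski's theorem there is an $\eta_i\in F_i$ with $\mathfrak a_i\subset\eta_i\cO_{F_i}$, all of whose conjugates have size $\asymp X_i^{-1}$. Expand $c_i/\eta_i$ in a fixed $F$-basis of $F_i$ whose $\cO_F$-span contains $\cO_{F_i}$, and index the coefficients by the Galois orbit of $i$.

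In this way $C$ is determined by a vector $u\in\cO_F^r$. At each archimedean place, $c$ is obtained from $(u_l/X_l)_l$ by a matrix which is block diagonal along the Galois orbits, and bounded together with its inverse. Suppose that $u_l/X_l$ is confined to a disc of radius $O(\delta)$ at the places in a set $V$ where $l$ is not coarse, and is bounded at the other places. By \eqref{eq:share}, the number of possible $u_l$ is then
\begin{equation}\label{eq:box}
\ll1+\exp(x_l)\prod_{v\in V}\delta^{e_v}\ll\exp(x_l)\prod_{v\in V}\delta^{e_v}.
\end{equation}
Note that $c$ is bounded at every place with $j_v(C)\ne0$.

\emph{Regular classes.} Choose the $u_l$ one Galois orbit at a time, in order of increasing $x_l$. Each $I_v$ is an initial segment in this order. As soon as the coordinates in $I_v$ have been chosen, choose a ball from Lemma \ref{lem:regular} at $v$. By \eqref{eq:box} the total contribution is
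\[
\ll\prod_{l=1}^r\Big(\exp(x_l)\prod_{v:\,l\notin I_v}\delta^{e_v}\Big)\prod_v\delta^{-e_v(r-|I_v|)-\eps},
\]
which is $\ll\delta^{-\eps}\exp|x|$ after renaming $\eps$.

\emph{Singular classes.} Choose $t\in C\cap T$ for each $C$. We may fix the stratum $\Sigma$, the set $J=J(t)$, and the set $V$ of places at which (A) fails, so that (B) holds there. The form $\bigwedge_{i\notin J}d\chi_i$ does not vanish on $T_t\Sigma$. Expanding it, we find a set $I$ such that $\bigwedge_{l\in I}du_l$ does not vanish on $T_t\Sigma$, and $I$ meets each Galois orbit in as many indices as the complement of $J$. We may fix $I$ too.

By B\'ezout's theorem, $(u_l)_{l\in I}$ determines $t$ up to $O(1)$ possibilities. For each $v\in V$ choose a point $k_v$ of a $\delta$-net with $c=\chi(k_v)+O(\delta)$, as in Corollary \ref{cor:tube}. By \eqref{eq:box}, the number of classes with given $k_v$ is
\[
\ll\exp\big(|x|-x(J)\big)\prod_{v\in V}\delta^{e_v(r-|J|)}.
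\]
By Corollary \ref{cor:tube} and Lemma \ref{lem:dichotomy}, $j_v(C)\ll\delta^{-e_vy_v(J)}$ for $v\notin V$, and $j_v(C)\ll\delta^{-e_v(y_v(J)-|J|)}W_{e_vr}(k_v)$ for $v\in V$. Summing over the $k_v$ with \eqref{eq:net}, we obtain
\[
\ll\delta^{-\eps}\exp\big(|x|-x(J)\big)\prod_v\delta^{-e_vy_v(J)}\le\delta^{-\eps}\exp|x|
\]
by \eqref{eq:share}. \qed

\section{The second moment of Hecke eigenvalues and the density theorem}\label{sec:main}

\subsection{The geometric side}
Fix an open compact subgroup $K_0=\prod_{v<\infty}K_v$ of $H(\bA_{\mathrm{fin}})$, and put $\Gamma:=H(F)\cap K_0$. By strong approximation, $M:=H(F)\backslash H(\bA)/K_0=\Gamma\backslash G$, and this space is compact. For $\alpha\in H(F_S)$ let $h_\alpha$ be the characteristic function of $K_0\alpha K_0$. The Hecke operator is $T_\alpha:=R(h_\alpha)$, where $R$ is the right regular representation, and its degree is $\deg\alpha:=|K_0\alpha K_0/K_0|$. Put $K_\delta:=\prod_{v\mid\infty}K_{v,\delta}$.

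\begin{proposition}\label{prop:HS}
Let $\psi$ be a measurable function on $G$ with $|\psi|\le\delta^{-d}\mathbf 1_{K_\delta}$. Then the Hilbert--Schmidt norm on $L^2(M)$ satisfies
\[
\|R(\psi)T_\alpha\|_{\mathrm{HS}}^2\ll(\delta^{-1}\deg\alpha)^\eps\,(\delta^{-d}+\deg\alpha)\deg\alpha.
\]
\end{proposition}

\begin{proof}
We have $\psi*\psi^*\ll\delta^{-d}\mathbf 1_{K_{2\delta}}$. Renaming $2\delta$ as $\delta$, we must bound
\[
\int_{H(F)\backslash H(\bA)}\sum_{\gamma\in H(F)}f(g^{-1}\gamma g)\,dg=\sum_{\{\gamma\}}\tau(H_\gamma)\int_{H_\gamma(\bA)\backslash H(\bA)}f(g^{-1}\gamma g)\,dg
\]
for $f:=\delta^{-d}\mathbf 1_{K_\delta}\otimes(h_\alpha*h_\alpha^*)\ge0$. Here we use Tamagawa measures. Every $\gamma$ is semisimple, with connected anisotropic centralizer.

Collect the $\gamma$ in a class $C$. At most $|\ker^1(F,H_\gamma)|$ rational conjugacy classes lie in one $H(\bA)$-orbit. By \cite{San,Ko2} and the Hasse principle, $\tau(H_\gamma)|\ker^1(F,H_\gamma)|=|\operatorname{Pic}H_\gamma|$. This number depends only on the root datum with its Galois action, so it is bounded.

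Let $X_C$ be the Galois module of characters of $H_\gamma$. It depends only on $C$ and has no invariants. The measures $m_C$ are the square roots of the absolute values of an $F$-rational invariant section of the square of the canonical bundle of $C$. By the product formula, the contribution of $C$ is therefore
\begin{equation}\label{eq:class}
\ll L(1,X_C)\prod_{v\mid\infty}j_v(C)\prod_{v<\infty}L_v(1,X_C)^{-1}J_v(C,f_v).
\end{equation}

Assume that this is not zero. Let $S_1\supset S$ be a sufficiently large fixed finite set of finite places. The number $D(\gamma)\in F^\times$ is integral outside $S_1$, of size $\ll(\deg\alpha)^{O(1)}$ in $S$, and bounded at the other places. So the set $S_C$ of its prime divisors outside $S_1$ satisfies $\prod_{v\in S_C}q_v\ll(\deg\alpha)^{O(1)}$, where $q_v$ is the order of the residue field.

Let $v\notin S_1\cup S_C$, and take $\gamma_v\in C\cap H(\cO_v)$. Each $1-\beta(\gamma_v)$ is zero or a unit. By \cite[Proposition 7.1]{Ko1}, the centralizer of $\gamma_v$ is then reductive over $\cO_v$, and $C\cap H(\cO_v)$ is a single $H(\cO_v)$-orbit. Thus $X_C$ is unramified at $v$, and by the order formula for finite reductive groups
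\[
J_v(C,f_v)=q_v^{-\dim C}\,|H(\mathbb F_{q_v})|/|H_{\gamma_v}(\mathbb F_{q_v})|=L_v(1,X_C)\big(1+O(q_v^{-2})\big).
\]
By Lemma \ref{lem:vol}(2), the places in $S_C$ contribute $(2^rc_0)^{|S_C|}\ll(\deg\alpha)^\eps$ to \eqref{eq:class}. By Lemmas \ref{lem:vol}(1) and \ref{lem:hecke}, those in $S_1$ contribute $\ll(\deg\alpha)^{1+\eps}$.

The splitting field of $X_C$ has bounded degree, and hence discriminant $\ll(\deg\alpha)^{O(1)}$. By Artin's induction theorem, a power of $L(s,X_C)$ is a quotient of products of zeta functions of its subfields. The Brauer--Siegel theorem gives $L(1,X_C)\ll(\deg\alpha)^\eps$. So \eqref{eq:class} is $\ll(\deg\alpha)^{1+\eps}\prod_{v\mid\infty}j_v(C)$.

It remains to locate $c=\chi(C)$. Let $F'/F$ be a finite Galois extension splitting $H$. For a place $w$ of $F'$ above $v\in S$, let $\Lambda_w$ be the dominant Cartan coordinate of $\alpha_v$ in $H(F'_w)$. It is normalized so that $\alpha_v$ has norm $q_w^{\langle\omega_i,\Lambda_w\rangle}$ in the $i$-th fundamental representation. As $C$ meets $K_v\alpha_vK_v\alpha_v^{-1}K_v$, we have $|c_i|_w\ll q_w^{\langle\omega_i,\Lambda_w-w_0\Lambda_w\rangle}$. Put
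\[
\Lambda_0:=[F':F]^{-1}\sum_w(\Lambda_w-w_0\Lambda_w)\log q_w.
\]
The volume of a double coset is comparable to the modulus character of its Cartan coordinate, so $\langle\rho,\Lambda_0\rangle=\log\deg\alpha+O(1)$. Moreover $c_i$ lies in a fractional ideal of $F'$, independent of $C$, of norm $\gg\exp(-[F':F]\langle\omega_i,\Lambda_0\rangle)$.

In each Galois orbit choose $i$ with minimal $\langle\omega_i,\Lambda_0\rangle$, and let $\mathfrak a_i$ be the intersection of this ideal with $F_i$. Let $\Lambda$ be the Galois average of $\Lambda_0$, increased if necessary by a multiple of $\rho^\vee$ until $\langle\rho,\Lambda\rangle\ge d\log(1/\delta)$. Proposition \ref{prop:count} now applies with $\exp|x|\ll\deg\alpha+\delta^{-d}$, and the assertion follows.
\end{proof}

\subsection{The main theorem}
Give $G$ the left-invariant metric defined by the Killing form and the Cartan involution, and let $\Delta$ be its Laplace operator. For $\sigma\in\widehat K$ let $\{\phi_j\}$ be an orthonormal basis of the $\sigma$-isotypic space $L^2_\sigma(M)$, with $\Delta\phi_j=\mu_j^2\phi_j$. If $K_v$ is hyperspecial for all $v\in S$, we may assume that $T_\alpha\phi_j=\lambda_j(\alpha)\phi_j$, so that $\|T_\alpha\phi_j\|=|\lambda_j(\alpha)|$.

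\begin{thm}[\bf Second moment of Hecke eigenvalues]\label{thm:main}
Let $H$ be an anisotropic, simply connected, absolutely almost simple group over a number field $F$, with $d=\dim G/K>0$. Let $S$ be a finite set of finite places, $\sigma\in\widehat K$, and $\eps>0$. Then, for all $\mu\ge1$ and $\alpha\in H(F_S)$,
\[
\sum_{\mu_j\le\mu}\|T_\alpha\phi_j\|^2\ll(\mu\deg\alpha)^\eps\,(\mu^d+\deg\alpha)\deg\alpha.
\]
\end{thm}

\begin{proof}
If $\Delta\phi=\mu_j^2\phi$ with $\mu_j\le\mu$, then $\|R(\exp X)\phi-\phi\|\le\|R(X)\phi\|\le|X|\mu\|\phi\|$. Put $\delta:=c/\mu$ with a small constant $c$. Let $A_\delta$ be the average of $R(\exp X)$ over the product of the $\delta$-balls in the spaces $\p$ at the archimedean places, and let $\Pi_\sigma$ be the projector onto $L^2_\sigma(M)$. Since $T_\alpha$ commutes with $G$, we get $\|T_\alpha\phi_j\|\le2\|A_\delta\Pi_\sigma T_\alpha\phi_j\|$ for $\mu_j\le\mu$. By the Cartan decomposition, $A_\delta\Pi_\sigma=R(\psi)$ with $\psi\ll_\sigma\delta^{-d}\mathbf 1_{K_\delta}$. Now apply Proposition \ref{prop:HS}.
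\end{proof}

\subsection{Density and equidistribution}
As in \cite{RW}, let $\F_\sigma(\mu)$ be the multiset of automorphic representations in which $\pi$ is counted with the dimension of the $\pi$-isotypic part of the span of $\{\phi_j\mid\mu_j\le\mu\}$. For a finite place $v$, let $\pp(\pi_v)$ be the infimum of the $\pp\ge2$ for which the smooth matrix coefficients of $\pi_v$ lie in $L^\pp(H(F_v))$. Thus $\pi_v$ is tempered exactly when $\pp(\pi_v)=2$.

We use some standard facts. Let $A_v^+$ be the finitely generated monoid obtained by evaluating the dominant cocharacters of a maximal split torus at a uniformizer. Then $H(F_v)=\Omega A_v^+\Omega$ for a compact set $\Omega=\Omega^{-1}$. Choose an open compact subgroup $K_v'$ with an Iwahori factorization, contained in $K_v$ and in its conjugates by $\Omega$. Let $e_v'$ be its idempotent, and put $E_a:=e'_vae'_v$. On $A_v^+$, both $E_a$ and $\deg'a:=|K_v'aK_v'/K_v'|$ are multiplicative, and $\deg'a$ grows exponentially.

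\begin{cor}[\bf Sarnak's density hypothesis]\label{cor:density}
For every finite place $v$, every $\pp\ge2$ and every $\mu\ge1$,
\[
\#\{\pi\in\F_\sigma(\mu)\mid\pp(\pi_v)\ge\pp\}\ll\mu^{2d/\pp+\eps}.
\]
\end{cor}

\begin{proof}
For $\pp=2$ take $\alpha=1$ in Theorem \ref{thm:main}. Let $\pp>2$, and let $a_1,\dots,a_m\ne1$ generate $A_v^+$. Suppose that each $\pi_v(E_{a_l})$ has spectral radius less than $(\deg'a_l)^{-1/\pp}$. Then $\|\pi_v(E_a)\|\ll_\pi(\deg'a)^{-1/\pp'}$ on $A_v^+$ for some $\pp'<\pp$. Summing a matrix coefficient of a $K_v$-fixed vector over $\Omega A_v^+\Omega$, we find $\pp(\pi_v)<\pp$.

So if $\pp(\pi_v)\ge\pp$, there is an $l$ with $\|\pi_v(E_a)\|\ge(\deg'a)^{-1/\pp}$ for all powers $a$ of $a_l$. For each $l$ choose a power with $\deg'a\asymp\mu^d$. Apply Theorem \ref{thm:main} with $S=\{v\}$, with $K_v'$ in place of $K_v$, and with $T_a=\deg'a\cdot R(E_a)$. Since $\dim\pi_v^{K_v}$ is uniformly bounded \cite{Be}, we obtain
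\[
\sum_{\pi\in\F_\sigma(\mu)}\|\pi_v(E_a)\|^2\ll\mu^\eps.
\]
Each $\pi$ to be counted contributes $\gg\mu^{-2d/\pp}$ to one of these $m$ sums.
\end{proof}

For $x,y\in G/K$ put
\[
\mathcal N_\alpha(x,y;\delta):=\#\{\gamma\in H(F)\cap K_0\alpha K_0\mid\dist(x,\gamma y)\le\delta\}.
\]
Its mean over $(\Gamma\backslash G/K)^2$ is $\overline{\mathcal N}:=\deg\alpha\cdot\vol(B_\delta)/\vol(M)\asymp\delta^d\deg\alpha$, where $B_\delta\subset G$ is the preimage of the $\delta$-ball around the origin. Equidistribution is thus impossible when $\deg\alpha$ is much smaller than $\delta^{-d}$.

\begin{cor}[\bf Hecke points at the pigeonhole scale]\label{cor:points}
For every $\eta>0$ there is an $\eta'>0$ such that, whenever $\alpha\in H(F_S)$ and $\deg\alpha\ge\delta^{-d-\eta}$,
\[
\iint_{(\Gamma\backslash G/K)^2}\big|\mathcal N_\alpha(x,y;\delta)/\overline{\mathcal N}-1\big|^2\,dx\,dy\ll_\eta(\deg\alpha)^{-\eta'}.
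\]
\end{cor}

\begin{proof}
Put $\psi:=\mathbf 1_{B_\delta}/\vol B_\delta$. Up to a constant, the integral is the squared Hilbert--Schmidt norm of $R(\psi)T_\alpha/\deg\alpha$ on the orthogonal complement of the constants. Write $\alpha=\omega a\omega'$ with $a\in\prod_{v\in S}A_v^+$ and $\omega,\omega'$ in the product of the sets $\Omega$. Then $T_\alpha/\deg\alpha$ is $R(E_a)$ composed on both sides with contractions. As $a$ is a product of generators, we can write $a=a'a''$ with $\deg'a'\asymp\delta^{-d}$ and $\deg'a''\asymp\delta^d\deg\alpha$.

Proposition \ref{prop:HS}, at the level given by the $K_v'$, yields $\|R(\psi)R(E_{a'})\|_{\mathrm{HS}}\ll\delta^{-\eps}$. By Clozel's theorem \cite{Cl3}, there is a $\pp_0<\infty$ such that the representation of $H(F_v)$ on $L^2_0(H(F)\backslash H(\bA))$ has a dense set of vectors with matrix coefficients in $L^{\pp_0}$. Hence $R(E_{a''})$ has norm $\ll(\delta^d\deg\alpha)^{-c}$ on this space, for some $c>0$. The assertion follows on multiplying the two bounds.
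\end{proof}

Let $\Gamma_S:=H(F)\cap\prod_{v\notin S}K_v$, the product being over finite places, and assume that $H(F_S)$ is not compact. Let $\|\cdot\|$ be the height on $H(F_S)$ given by a faithful representation. Define $\mathsf a>0$ by $\vol\{\|g\|\le X\}=X^{\mathsf a+o(1)}$. Following \cite{GGN}, let $\zeta(x,y)$ be the infimum of the $\zeta$ such that, for all small $\delta$, some $\gamma\in\Gamma_S$ satisfies $\dist(x,\gamma y)\le\delta$ and $\|\gamma\|\le\delta^{-\zeta}$.

\begin{cor}[\bf Optimal Diophantine exponent]\label{cor:dioph}
For almost all $(x,y)\in(G/K)^2$ one has $\zeta(x,y)=d/\mathsf a$.
\end{cor}

\begin{proof}
The pairs in $(\Gamma\backslash G/K)^2$ which admit a solution for given $\delta$ and $\zeta$ have measure at most $\delta^{d-\mathsf a\zeta+o(1)}$. This gives the lower bound, which is due to \cite{GGN}. Conversely, the ball of height $X$ meets $(\log X)^{O(1)}$ double cosets, so it contains an $\alpha$ with $\deg\alpha=X^{\mathsf a+o(1)}$. For $\zeta>d/\mathsf a$, apply Corollary \ref{cor:points} with $\delta=2^{-m}$ and $X=\delta^{-\zeta}$. By Chebyshev's inequality and the Borel--Cantelli lemma, almost every pair has $\mathcal N_\alpha(x,y;\delta)>0$ for all large $m$.
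\end{proof}

\section{Examples}\label{sec:ex}

Let $F\ne\Q$ be totally real. If $H$ is compact at one real place and non-compact at another, then it is anisotropic and our results apply. At a place $v$ where $H$ splits and $K_v$ is hyperspecial, let $q_v^{\theta_j(v)}$ be the largest absolute value of an entry of the Satake parameter of $\phi_j$, normalized as in Section \ref{sec:example}.

\subsection{Hyperbolic manifolds}
Let $H$ be the spin group of a quadratic form over $F$ which has signature $(n,1)$, $n\ge4$, at one real place and is definite at the others. Then $\Gamma\backslash G/K$ is a compact hyperbolic $n$-orbifold. For $0\le\theta\le(n-1)/2$, Corollary \ref{cor:density} gives
\[
\#\{j\mid\mu_j\le\mu,\ \theta_j(v)\ge\theta\}\ll\mu^{n\left(1-\frac{2\theta}{n-1}\right)+\eps}.
\]
Since $\sigma$ is arbitrary, this applies to differential forms and spinors as well as to functions.

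\subsection{Unitary and exceptional groups}
For a special unitary group of signature $(n,1)$ at one place and definite at the others, attached to a Hermitian form or to a division algebra with involution, the bound is $\mu^{2n-4\theta+\eps}$ for $0\le\theta\le n/2$. For compact congruence quotients of the octonionic hyperbolic plane, where $H$ has type $F_4$, at most $O(\mu^{32/\pp+\eps})$ forms have $\pp(\pi_v)\ge\pp$.

\end{document}
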